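\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Cdim}{\operatorname{Cdim}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathtt{1}}
\newcommand{\two}{\mathtt{2}}
\newcommand{\Cs}{\mathsf{C}}
\newcommand{\Fs}{\mathsf{F}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{\textbf{THEOREM}}[section]
\newtheorem{lemma}[theorem]{\textsc{Lemma}}
\newtheorem{proposition}[theorem]{\textsc{Proposition}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\textsc{Definition}}
\newtheorem{question}[theorem]{\textsc{Question}}

\begin{document}
\title{Quasispheres and the halting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification.} Primary 30L10,
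Secondary 03D35, 28A80, 30C62.}

\begin{abstract}
We show that no algorithm decides whether the self-similar two-sphere given by
a finite subdivision rule is a quasisphere, and that the conformal dimensions of
these spheres are exactly the upper semicomputable numbers $Q\ge 2$. It is also
undecidable whether a self-similar weight in the plane is comparable to a
quasiconformal Jacobian.
\end{abstract}
\maketitle

\section{Introduction}
Let $f\colon (X,d)\to(Y,d')$ be a homeomorphism of metric spaces. One calls $f$
\emph{quasisymmetric} when some homeomorphism $\eta$ of $[0,\infty)$ satisfies
\[
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)
\]
for all triples of distinct points. A \emph{quasisphere} is a quasisymmetric
image of the round sphere $\Ss^2$.

The uniformization problem asks how quasispheres can be recognized. Bonk and
Kleiner \cite{BK} answered it for Ahlfors $2$-regular spheres. For general
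spheres they gave a criterion in terms of combinatorial moduli at all scales.
Lohvansuu, Rajala and Rasimus found a second general criterion, based on the
metric doubling measures of David and Semmes \cite{DS}.

\begin{theorem}[\cite{LRR}, Theorem 1.2]\label{LRRthm}
A linearly locally connected metric two-sphere is a quasisphere exactly when it
supports a weak metric doubling measure of dimension $2$.
\end{theorem}

Neither criterion is a finite test, and the authors of \cite{LRR} expected that
no easily applicable one would be found. Such a test is wanted above all for
self-similar spheres. A finite subdivision rule $R$ describes a self-similar
sphere $X_R$ by finitely many combinatorial data; see Section \ref{sec:prel}.
The problem of deciding which rules are conformal goes back to Cannon \cite{Can}
and to Cannon, Floyd and Parry \cite{CFP}.

The known results are all on the positive side. Rules with enough symmetry give
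quasispheres \cite{CFP}, \cite{Mey}. For an expanding Thurston map with
hyperbolic orbifold and no periodic critical points, the sphere is a quasisphere
if and only if there is no Thurston obstruction \cite{BM}, \cite{HP}, and this
can be decided \cite{BBY}. According to the recent preprint \cite{BS}, even its
conformal dimension can be read off from one finite matrix. A proof of Cannon's
conjecture, that a two-sphere bounding a hyperbolic group is always a
quasisphere, has been announced in \cite{OAI}.

Our main result shows that for general rules there is no finite test at all. We
write $\Cdim X$ for the Ahlfors regular conformal dimension, the infimum of the
numbers $s$ for which $X$ is quasisymmetric to an Ahlfors $s$-regular space. It
equals $2$ for a quasisphere.

\begin{theorem}\label{mainthm}
There is an algorithm that converts a counter machine $\M$ and an integer
$Q\ge3$ into a subdivision rule $R$ with the following properties.
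\begin{enumerate}
\item If $\M$ halts, then $X_R$ is a quasisphere, and $R$ is conformal in the
sense of Cannon.
\item If $\M$ does not halt, then $\Cdim X_R\ge Q$, and $R$ is not conformal.
\end{enumerate}
Hence no algorithm decides whether $X_R$ is a quasisphere or whether $R$ is
conformal, and none computes $\Cdim X_R$ up to a fixed multiplicative error.
\end{theorem}

By Theorem \ref{LRRthm}, the existence of a weak metric doubling measure of
dimension $2$ on $X_R$ is undecidable as well. The construction is precise
enough to determine all values of the conformal dimension. A real number is
\emph{upper semicomputable} if it is the infimum of a computable sequence of
rationals.

\begin{theorem}\label{dimthm}
A real number $Q$ equals $\Cdim X_R$ for some subdivision rule $R$ if and only if
$Q\ge2$ and $Q$ is upper semicomputable.
\end{theorem}

In particular, there is a single rule whose conformal dimension is not a
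computable number. Our last result concerns the quasiconformal Jacobian problem
\cite{DS}, \cite{BHS}, which asks for a description of the weights comparable to
Jacobians of quasiconformal maps.

\begin{theorem}\label{jacthm}
There is an algorithm that converts a counter machine $\M$ into a graph-directed
self-similar set $\Sigma\subset\R^2$ such that the weight
$\omega=\min\{1,\dist(\cdot,\Sigma)\}^2$ has the following properties.
\begin{enumerate}
\item If $\M$ halts, then $\omega$ is comparable to the Jacobian of a
quasiconformal map of $\R^2$.
\item If $\M$ does not halt, then $\omega\,dx$ is not a weak metric doubling
measure of dimension $2$, and $\omega$ is comparable to no such Jacobian.
\end{enumerate}
\end{theorem}

To prove these theorems we build a sphere that is flat outside a self-similar
system of \emph{wires}. A wire is a Cantor set of parallel curves, so many that
they force a large conformal dimension. Every curve has to pass through a copy
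of the machine, and is cut there if the machine halts. The counters are stored
in the position of the curve within its wire. The difficulty is that curves on a
surface cannot cross, so only order-preserving operations on the counters are
available. In addition, the machine must itself be built from wires, which
contain further copies of it.

Undecidable properties of self-affine sets were found by Dube \cite{Dube} and by
Jolivet and Kari \cite{JK}. Bartholdi and Mitrofanov \cite{BaM} simulated
counter machines by recursively defined maps of a Cantor set, without the
constraint of order. Undoing a computation by its mirror image is an idea of
Bennett \cite{Ben}. Theorem \ref{dimthm} is an analogue of the description by
Hochman and Meyerovitch \cite{HM} of the entropies of multidimensional shifts of
finite type. Our upper bound for moduli is related to Ha\"issinsky's work
\cite{Hai} on planar sets of conformal dimension less than two.

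\section{Preliminaries}\label{sec:prel}
A \emph{subdivision rule} $R$ consists of a finite set of labels, a model polygon
for each label, and a decomposition of each model into finitely many polygonal
cells. Every cell has a label and a \emph{placement}, a homeomorphism from the
model with that label onto the cell which matches the vertices. The rule also
includes an initial decomposition of $\Ss^2$ into labelled and placed cells.
Subdividing $k$ times gives the \emph{tiles of level $k$}, and $|T|$ denotes the
level of a tile $T$.

We always require that the subdivisions of adjacent tiles agree along common
edges, that boundedly many tiles of one level meet at a vertex, and that the
diameters of the tiles tend to zero with the level. In the language of
\cite{CFP}, the rule has bounded valence and mesh approaching zero. Algorithms
work with its finite combinatorial description.

\vskip5pt
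A \emph{chain} is a finite sequence of tiles of one level in which consecutive
tiles intersect. The \emph{star} $\St(T)$ is the union of the tiles of level
$|T|$ that meet $T$. The labelled complexes formed by the tiles of level $|T|$
that meet $\St(T)$ fall into finitely many isomorphism \emph{types}. An
isomorphism extends to all subdivisions, and so to a homeomorphism. Hence there
is $k_0\ge1$ such that for every $T$ and every $k\ge k_0$,
\begin{equation}\label{k0}
\text{no chain of four tiles of level $|T|+k$ joins $T$ to $\partial\St(T)$,}
\end{equation}
and some tile of level $|T|+k$ has its star in the interior of $T$.

Let $\kappa(x,y)$ be the largest $k$ such that $x$ and $y$ lie in intersecting
tiles of level $k$, or $0$ if there is none. By \eqref{k0},
$\kappa(x,z)\ge\min\{\kappa(x,y),\kappa(y,z)\}-k_0$. For $\theta<1$ close to
$1$, the function $\theta^{\kappa}$ is therefore comparable to a metric
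\cite[Chapter 14]{Hei}. We let $X_R$ be the sphere with this \emph{visual
metric}; different choices are quasisymmetrically equivalent. A tile of level $k$
contains a ball, and is contained in a ball, of radius comparable to $\theta^k$.
Since there are finitely many types, $X_R$ is \emph{approximately self-similar}:
every ball, rescaled to unit radius, is uniformly bi-Lipschitz to an open subset
of $X_R$. In particular, $X_R$ is doubling and linearly locally connected.

\vskip5pt
Let $\Gamma_k(T)$ be the family of chains of level $|T|+k$ in $\St(T)$ that join
$T$ to $\partial\St(T)$. Given weights $\rho\ge0$ on the tiles of that level, the
\emph{$\rho$-length} of a chain is the sum of $\rho$ over its distinct tiles. For
$p\ge1$ let $\rho_{T,k}$ minimize $\|\rho\|_p^p=\sum\rho^p$ among the weights
that give length at least $1$ to all chains in $\Gamma_k(T)$. It is supported in
$\St(T)$ and depends only on the type of $T$. Set
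\[
A_p(k)=\max_T\|\rho_{T,k}\|_p^p .
\]
This is nonincreasing in $p$. By passing to a subchain we see that
\begin{equation}\label{cross}
\begin{gathered}
\text{a chain of level $|T|+k$ that meets $T$ and is not contained}\\
\text{in $\St(T)$ has $\rho_{T,k}$-length at least $1$.}
\end{gathered}
\end{equation}

We use two known results. The first is the form of the Bonk--Kleiner criterion
given in \cite[Corollary 3.5]{BouK}. The second is due to Keith and Kleiner and
to Carrasco Piaggio; see \cite{Car}.

\begin{theorem}\label{known}
Let $R$ be a subdivision rule.
\begin{enumerate}
\item If $\sup_kA_2(k)<\infty$, then $X_R$ is a quasisphere.
\item $\Cdim X_R=\inf\{p\ge1: A_p(k)\to0\text{ as }k\to\infty\}$.
\end{enumerate}
\end{theorem}

For approximately self-similar spaces, these references use the combinatorial
modulus of all curves of diameter at least a small constant $d_0$. Up to constant
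factors and bounded shifts of $k$, that modulus and $A_p(k)$ bound each other.
One direction follows from \eqref{cross}, applied to the tiles of a fixed large
level. The other follows by choosing one tile of each type.

About Cannon's notion of conformality we need only two facts. A rule is conformal
if a homeomorphism onto the round sphere makes all tiles uniformly round
\cite[Theorem 7.1]{Can}, as happens when $X_R$ is a quasisphere. And conformality
requires, by definition, that for each ring the numbers
$\sup_\rho H_\rho^2/\|\rho\|_2^2$ stay away from zero as the level increases.
Here $H_\rho$ is the least total weight of the tiles met by a curve crossing the
ring.

\vskip5pt
A doubling measure $\mu$ is a \emph{weak metric doubling measure of dimension
$2$} if for some $c>0$ and all $x,y$,
\begin{equation}\label{wmdm}
\limsup_{\delta\to0}\ \inf\sum_i\mu(B_{x_{i-1}x_i})^{1/2}\ge c\,\mu(B_{xy})^{1/2}.
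\end{equation}
Here $B_{xy}=B(x,d(x,y))\cup B(y,d(x,y))$, and the infimum is over the finite
sequences from $x$ to $y$ with steps at most $\delta$. Jacobians of
quasiconformal maps of $\R^2$ define such measures \cite{DS}.

\begin{definition}
A \emph{counter machine} $\M$ with $d$ counters has finitely many states,
including an initial state $\sigma_0$ and a halting state. To each other state
$\sigma$ and each set $z\subset\{1,\dots,d\}$ it assigns a state $\sigma'$ and a
vector $\epsilon\in\{-1,0,1\}^d$, with $\epsilon_i\ge0$ for $i\notin z$. One step
takes the configuration $(\sigma,a)$, $a\in\{0,1,2,\dots\}^d$, to
$(\sigma',a+\epsilon)$, where $z=\{i:a_i>0\}$.
\end{definition}

We start $\M$ from $(\sigma_0,0)$. Its configuration after $j$ steps is
$(\sigma_j,a^j)$, and $s_j$ is the sum of the entries of $a^j$. Counter machines
compute all computable functions, and it is undecidable whether $\M$ halts
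\cite{Min}.

\section{Proofs of Theorems \ref{mainthm} and \ref{dimthm}}
Both theorems are consequences of the next proposition, whose proof occupies
Sections \ref{sec:circ}--\ref{sec:prop}.

\begin{proposition}\label{mainprop}
Let $\M$ be a counter machine with $d$ counters such that $s_j\le j+c_0$ for all
$j$. Given integers $m\ge2$ and $h\ge2d+c_0$, one can effectively construct a
subdivision rule $R=R(\M,m,h)$ with the following properties. Let $p\ge2$ and
\[
t_j=m^{2s_j-j/(p-1)} .
\]
\begin{enumerate}
\item If $\M$ halts, or if $\sup_jt_j=\infty$, then $A_p(k)$ is bounded. If
moreover $p>2$, then $A_p(k)\to0$.
\item There is a constant $C_0$, computable from $\M$ and $m$, such that the
following holds. If $\M$ does not halt, $m\ge4^{p-1}$ and
$C_0\sum_jt_j\le2^{h-1}$, then $A_p(k)\to\infty$ and $R$ is not conformal.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{mainthm}]
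Insert $4Qd$ idle steps before each step of $\M$. Then $s_j\le j/(4Q)$, so that
$t_j\le m^{-j/(2Q)}$ for $p=Q$. Take $m=4^{Q-1}$, and compute $h\ge2d$ with
$C_0\sum_{j\ge0}m^{-j/(2Q)}\le2^{h-1}$. Let $R=R(\M,m,h)$. If $\M$ halts, then
$A_2$ is bounded, so $X_R$ is a quasisphere and $R$ is conformal. Otherwise
$A_Q(k)\to\infty$, so $\Cdim X_R\ge Q$, and $R$ is not conformal.
\end{proof}

The necessity in Theorem \ref{dimthm} comes from a familiar submultiplicative
inequality; compare \cite{BouK}.

\begin{lemma}\label{usc}
For every subdivision rule $R$, the number $\Cdim X_R$ is upper semicomputable.
\end{lemma}

\begin{proof}
Let $k\ge k_0$, and let $L$ bound the number of tiles in a star. For a chain in
$\Gamma_{k+l}(T)$, the tiles of level $|T|+k$ containing its members form a chain
in $\Gamma_k(T)$. By \eqref{k0} and \eqref{cross}, the original chain has
$\rho_{K,l}$-length at least $1$ for each of these tiles $K$. It therefore has
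length at least $1$ for the weight $\sum_K\rho_{T,k}(K)\rho_{K,l}$, and
\[
A_p(k+l)\le L^{p-1}A_p(k)A_p(l).
\]
Thus $A_p(k)\to0$ if and only if $L^{p-1}A_p(k)<1$ for some $k\ge k_0$. For
rational $p$, the last inequality is witnessed by rational weights on finitely
many finite complexes, one for each type. The rationals $p$ with $A_p(k)\to0$ can
thus be listed by an algorithm, and Theorem \ref{known} applies.
\end{proof}

\begin{lemma}\label{clock}
Let $Q>2$ be upper semicomputable and $\beta=1/(2Q-2)$. There are a non-halting
counter machine and constants $c,C>0$ such that
\[
s_j/j\to\beta\qquad\text{and}\qquad s_j\le\beta j-cj^{2/3}+C .
\]
\end{lemma}

\begin{proof}
Take a computable sequence of rationals $Q_i\downarrow Q$, and write
$(1-1/i)/(2Q_i-2)=u_i/v_i$ with nonnegative integers $u_i<v_i$. Let $\mathcal G$
be a counter machine that runs forever and holds $u_i$ and $v_i$ in two of its
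counters on its $i$-th visit to a distinguished state.

Our machine works in stages $r=1,2,\dots$. In stage $r$ it performs one step of
$\mathcal G$, and copies the pair $(u_i,v_i)$ if a new one has appeared. Then it
runs for $r^2$ steps, and increments a main counter in the last $u_i$ of each
$v_i$ consecutive steps. Here $(u_i,v_i)$ is the latest pair, or $(0,1)$ if there
is none yet. An interval of given length can be measured repeatedly by moving
that many units back and forth between two counters, and two nested timers of
length $r$ measure $r^2$ steps. Copying, and resetting the timers, takes $O(r)$
steps.

At a time $j$ in stage $r$ we have $j\approx r^3$ and $i\le r$. The main counter
is at most $\beta(1-1/r)j$, and all other counters are $O(r)$. This gives the
inequality. Stage $r$ lasts $r^2+O(r)$ steps and adds $(u_i/v_i)r^2+O(r)$ to the
main counter. Since $u_i/v_i\to\beta$, we get $s_j/j\to\beta$.
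\end{proof}

\begin{proof}[Proof of Theorem \ref{dimthm}]
Conformal dimension is at least topological dimension, so necessity follows from
Lemma \ref{usc}. The value $2$ occurs by Theorem \ref{mainthm}. Let $Q>2$ be
upper semicomputable, take $\M$ from Lemma \ref{clock}, and fix $m\ge4^{Q-1}$.
For $p=Q$ we have $t_j=m^{2(s_j-\beta j)}$, which is summable. If $h$ is large,
the rule $R(\M,m,h)$ therefore has $A_Q(k)\to\infty$. For each $p>Q$ we have
$t_j\to\infty$, and so $A_p(k)\to0$. Theorem \ref{known} gives $\Cdim X_R=Q$.
\end{proof}

\section{Circuits in the plane}\label{sec:circ}
We now construct $R(\M,m,h)$. Put $b=2m+1$. Every side of every model will be
divided into $b$ equal edges, and all placements will be affine on the sides. The
subdivisions of adjacent tiles then agree. One label is called \emph{flat}. Its
model is a triangle, divided into $b^2$ congruent flat triangles.

The other labels are called \emph{gates}, and their model is the unit square. The
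right side is the \emph{output} of the gate, and the left side is its
\emph{input}. There is one exception, the \emph{merge} $Y$. Its left side is
regarded as $b$ sides of equal length, and those numbered $2,4,\dots,2m$ from
below are its $m$ inputs. Inputs and outputs are called \emph{terminals}. Among
the $b$ edges of a terminal, those numbered $2,4,\dots,2m$ from below are its
\emph{ports} $1,\dots,m$.

By taking ports of ports, a finite word $u$ in the letters $1,\dots,m$ determines
an interval $[u]$ in each terminal. An infinite word determines a point, and is
called its \emph{address}. When the letters $1$ and $2$ are used to store numbers
we print them as $\one$ and $\two$.

The subdivision of a gate is specified by a \emph{circuit}: a planar diagram of
smaller gates, running from left to right, that joins some input ports to some
output ports. Each gate is also assigned an \emph{action}, an injective partial
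map from addresses at its inputs to addresses at its outputs. An address $ix$
enters the circuit at port $i$ as the address $x$, and similarly at the exit.

Juxtaposition denotes a \emph{string} of gates in series, acting from left to
right. A bar denotes the mirror image of a gate or a string, which has the
reflected circuit and the inverse action. All our statements pass to mirror
images by symmetry.

\vskip5pt
\emph{Edits.} The circuit of $Y$ consists of $m$ copies of $Y$. The $e$-th copy
joins the $m$ ports of the $e$-th input, in order, to the output port $e$. The
action of $Y$ takes the address $x$ at the $e$-th input to $ex$.

The circuit of the gate $P_i$ is one copy of $Y$, joining the $m$ input ports to
the output port $i$. Its action is $x\mapsto ix$.

All remaining gates are \emph{row gates}. In a row gate, the input port $i$ is
either unused or joined to the output port $i$ through a string, the \emph{$i$-th
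row}. We write $\Fs G$ for the gate with the string $G$ in all $m$ rows, and
$\langle G,G'\rangle$ for the gate with $G$ in row $\one$, $G'$ in row $\two$ and
no other rows. Define the gate $\Cs G$ by
\[
\Cs G=\langle G,\ \Cs G\rangle .
\]
Circular definitions of this kind are legitimate, because the right side refers
to the next level. If $G$ acts by $x\mapsto x'$, then $\Fs G$ acts by
$yx\mapsto yx'$ for each letter $y$, and $\Cs G$ acts by
$\two^n\one x\mapsto\two^n\one x'$ for each $n\ge0$. Gates and strings obtained
from the $P_i$ by $\Fs$, $\Cs$, juxtaposition and reflection are called
\emph{edits}.

A vector $a$ of counters is stored as the word
\[
\ul a=\two^{a_1}\one\,\two^{a_2}\one\cdots\two^{a_d}\one ,
\]
made of $d$ \emph{blocks}. We need the edits
\[
N=\Cs^d\Fs(P_\one^d),\qquad I_i=\Cs^{d-i+1}\Fs\Cs^{i-1}P_\two\quad(1\le i\le d),
\]
and the string $U_\epsilon$ consisting of $\Cs^{i-1}P_\two$ for each $i$ with
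$\epsilon_i=1$ and $\Cs^{i-1}\ol P_\two$ for each $i$ with $\epsilon_i=-1$. Thus
$N$ takes $\ul a\,yx$ to $\ul a\,y\,\ul0\,x$. The edit $I_i$ skips $d-i+1$ blocks
and one letter, and increments the $i$-th counter behind them. The string
$U_\epsilon$ takes $\ul a\,x$ to $\ul{a+\epsilon}\,x$.

\vskip5pt
\emph{The machine.} The gates defined next are all assigned the identity action.
The \emph{delay} is $D=D_1$, where
\[
D_i=\langle D_{i+1},\ \underbrace{D_i\cdots D_i}_{m^2}\rangle\quad(1\le i\le d),
\qquad D_{d+1}=W ,
\]
and $W$ is defined below. For the halting state $\sigma$, let $S_\sigma$ be the
row gate with no rows. For the other states $\sigma$, and for
$z\subset\{1,\dots,d\}$, put
\begin{align*}
S_\sigma&=D\,N\,M_{\sigma,1,\emptyset}\,\ol N,\\
M_{\sigma,i,z}&=\langle M_{\sigma,i+1,z},\ I_i\,M_{\sigma,i,z\cup\{i\}}\,\ol I_i\rangle
\qquad(1\le i\le d),\\
M_{\sigma,d+1,z}&=\Fs(U_\epsilon\,S_{\sigma'}\,\ol U_\epsilon),
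\end{align*}
where $\M$ assigns $(\sigma',\epsilon)$ to $(\sigma,z)$. Finally, the
\emph{wires} are
\[
W_0=\Fs(P_\one^d\,S_{\sigma_0}\,\ol P{}_\one^d),\qquad
W_i=\Fs(W_{i-1}W_{i-1})\quad(1\le i\le h),\qquad W=W_h .
\]
We do not distinguish between a wire and its mirror image. Only finitely many
gates have been defined.

Let us follow one step of the machine. Suppose that $\ul a\,yx$ enters
$S_\sigma$, where $y$ is a letter, $\sigma$ is not halting, and the entries of $a$
have sum $s$. After $D$ and $N$ the address is $\ul a\,y\,\ul0\,x$. The nested
gates $M$ now remove the letters of $\ul a$ one at a time. For each $\two$
removed from the $i$-th block, $I_i$ adds one to the $i$-th counter behind $y$,
and $i$ is recorded in $z$. The address that reaches $M_{\sigma,d+1,z}$ is
therefore $y\,\ul a\,x$, with $z=\{i:a_i>0\}$. It takes row $y$, and after
$U_\epsilon$ we have made the transition
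\begin{equation}\label{step}
\ul a\,yx\ \text{ at }S_\sigma\quad\leadsto\quad
\ul{a+\epsilon}\,x\ \text{ at the $y$-th of $m$ copies of }S_{\sigma'} .
\end{equation}
This took $s+d+1$ levels, and no address on the way had more than $s+2d+1$
letters in front of $x$. The gates to the right of $S_{\sigma'}$ mirror the edits
to its left. If $S_{\sigma'}$ returns the address it received, they restore
$\ul a\,yx$.

\vskip5pt
\emph{The tiles.} For $1\le i\le h$, draw each row of $W_i$ as two rectangles of
size $\frac12\times\frac1b$. In the other circuits, draw the gates as disjoint
small squares, parallel to the axes, in the interior of the model. Center each of
them at the height of the output port to which it leads. Each connection in the
circuit joins two vertical segments, and we draw it as the trapezoid that they
span. These trapezoids are disjoint, because the connections preserve order.

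Cut each trapezoid by vertical segments into pieces of diameter at most
$\frac12$. Label the pieces $W$ and place them by bilinear maps. We call such a
sequence of wires a \emph{strip}, and from now on strings are understood to
include their strips. Triangulate the rest of the model without adding vertices,
and label the triangles flat. These drawings have rational coordinates and do not
depend on $h$. The initial decomposition is the surface of a pyramid, with a
square base labelled $W$ and four flat faces.

\begin{lemma}
These data form a subdivision rule.
\end{lemma}

\begin{proof}
The placements of gates are $2^{-1/2}$-Lipschitz, and a flat tile has only flat
descendants. Hence the diameters of the tiles tend to zero. A new vertex lies in
at most two tiles of the previous level, so boundedly many tiles meet there. In
each model the cells at a vertex are flat, and a flat triangle has one cell at
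each vertex. Thus the number of tiles at a vertex grows by a bounded factor at
the next level, and is constant afterwards.
\end{proof}

To obtain the exact format of \cite{CFP}, orient all edges, let edges pass their
orientations on to their parts, and record the orientations of the sides in the
labels. The subdivision complex then has one vertex and one edge.

\begin{lemma}\label{traj}
Suppose that $\M$ does not halt. Let $x$ be any address at the input of $W$, and
let $k\ge0$. Under the actions of the gates of level $k$, the address $x$ travels
along a chain $\gamma_k(x)$ and leaves $W$ as $x$.
\end{lemma}

\begin{proof}
We use induction on $k$. It suffices to see that whenever an address passes a
gate, it can follow the circuit of that gate with the same result. For merges,
edits and the wires $W_1,\dots,W_h$ this is immediate from the definitions. The
gate $D_i$ only receives addresses that begin with $d-i+1$ blocks, and these
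follow its circuit. In $W_0$, the string $P_\one^d$ presents $S_{\sigma_0}$ with
an address that begins with $\ul0$. By \eqref{step}, the gates $M$ only receive
addresses that arise in the run of $\M$. These follow the circuits as described
above, and never reach the gate without rows.
\end{proof}

\section{Separating sets in wires}\label{sec:sep}
So far the actions are only prescriptions. We now show that connected sets obey
them. For a tile $T$ that is a gate, let $\Sigma_T$ be the intersection over $k$
of the union of the gates of level $|T|+k$ in $T$. For a string, take the union of
these sets over its tiles. Let $\Sigma$ be the set belonging to the base of the
pyramid. It is the union of the sets $\Sigma_T$ of any given level.

A gate inside a model meets the boundary of the model only in ports. Hence
$\Sigma_T$ meets $\partial T$ only in points of terminals that have addresses.
Two such sets of the same level can thus meet only in a terminal along which the
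two gates are joined.

\begin{definition}
Let $G$ be a string, and let $u$ and $v$ be finite words. We write
$G\colon u\to v$ if there is a relatively open and closed set $Z\subset\Sigma_G$
that contains exactly those points of $\Sigma_G$ on the input which lie in $[u]$,
and exactly those on the output which lie in $[v]$.
\end{definition}

Such sets can be united across terminals on which they are described by the same
word. This gives the following rules, where $\varnothing$ is the empty word.
\begin{enumerate}
\item[(a)] Always $G\colon\varnothing\to\varnothing$. If $G\colon u\to v$, then
$\ol G\colon v\to u$.
\item[(b)] If consecutive parts of a string satisfy $u\to v$ and $v\to w$, then
their union satisfies $u\to w$.
\item[(c)] If the $i$-th row of a row gate $G$ satisfies $u\to v$, then
$G\colon iu\to iv$.
\end{enumerate}

\begin{lemma}\label{transmit}
For every finite word $u$ we have $W\colon u\to u$.
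\end{lemma}

\begin{proof}
We use induction on the length $n$ of $u$; the case $n=0$ is (a). Call a word
\emph{short} if its length is less than $n$. By the induction hypothesis and (b),
every strip satisfies $w\to w$ for short $w$.

We first claim that for short $w$ and each letter $e$, some open and closed subset
of $\Sigma_Y$ is described by $[w]$ on the $e$-th input and by $[ew]$ on the
output, and misses the other inputs. If $w=\varnothing$, take the whole $e$-th
copy of $Y$ with its strips. If $w=iw'$, use induction on the length of $w$. Unite
the set for $w'\to w'$ in the incoming strip, the set for $i$ and $w'$ in the
$e$-th copy, and the set for $w\to w$ in the outgoing strip. The same argument
gives $P_i\colon w\to iw$ for short $w$.

Now (a)--(c) give the following, provided that all words carried by strips are
short. If $G\colon w\to w'$, then $\Fs G\colon yw\to yw'$ and
$\Cs G\colon\two^l\one w\to\two^l\one w'$. Also $D\colon\ul a\,w\to\ul a\,w$. So
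all operations used in \eqref{step} are valid for finite words.

Let $v$ be a word of length $n-h-1\ge0$, and let $v_j$ be $v$ with its first $j$
letters removed. We claim that
\begin{equation}\label{Srel}
S_{\sigma_j}\colon\ \ul{a^j}\,v_j\to\ul{a^j}\,v_j
\end{equation}
for all $j\le n-h-1$ up to the halting time, if there is one. The words that
occur in step $j$ have length at most
\[
s_j+2d+(n-h-1-j)\le n-1+2d+c_0-h\le n-1,
\]
so they are short. We prove \eqref{Srel} by downward induction on $j$.

If $\sigma_j$ is halting, the set belonging to $S_{\sigma_j}$ is empty and there
is nothing to prove. If $v_j=\varnothing$, we do not need to follow the new
counters. Indeed, by (a) and (c) the gates $N$ and $I_i$ satisfy $w\to w$ when $w$
consists of exactly the blocks that they skip. So the nested gates $M$ remove the
letters of $\ul{a^j}$ until the empty word is left, and (a) applies. In the
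remaining case, \eqref{step} and the rules reduce \eqref{Srel} for $j$ to
\eqref{Srel} for $j+1$.

The case $j=0$ gives $W_0\colon yv\to yv$ for every letter $y$. The circuits of
$W_1,\dots,W_h$ contain no strips, so (b) and (c) give $W\colon u\to u$. If
$n\le h$, the same conclusion follows from (a)--(c) alone.
\end{proof}

Let $\K$ be a finite family of tiles inside a string $G$. We say that $\K$
\emph{blocks} a word $u$ in $G$ if
$\Sigma_G\setminus\bigcup_{K\in\K}\operatorname{int}K$ has a relatively open and
closed subset that is described by $[u]$ on the input and misses the output. A
\emph{cut} is a family that blocks the empty word.

\begin{lemma}\label{cuts}
If $\M$ halts, then the empty family is a cut in every wire. If $\M$ does not
halt, then for each $j$ every wire contains $m^{2s_j}$ pairwise disjoint cuts,
each with at most $m^{h+1+j}$ tiles. All tiles in these cuts have the same level.
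\end{lemma}

\begin{proof}
By Lemma \ref{transmit}, the relations obtained in its proof hold for words of
any length. Blocking obeys three rules. If an initial part of a string satisfies
$u\to v$ and $\K$ blocks $v$ in the next gate, then $\K$ blocks $u$ in the string.
If $\K$ blocks $u$ in the $i$-th row of a gate, then it blocks $iu$ in the gate.
If each word of a given length is blocked by some family, then the union of these
families is a cut.

Consider the wire $W_i$ and a word $u$ of length $i+1+j$. Follow $u$ into the first
gate of its row until it reaches $W_0$, and then apply \eqref{step} $j$ times. It
arrives at a copy of $S_{\sigma_j}$ as the word $\ul{a^j}$. Different words $u$
lead to different copies, all of the same level. By the first two rules, any
family that blocks $\ul{a^j}$ in this copy blocks $u$ in $W_i$.

If $j$ is the halting time, the empty family will do, and the third rule proves
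the first claim. If $\M$ does not halt, the copy begins with the delay $D$. Each
letter $\two$ of $\ul{a^j}$ leads to $m^2$ gates in series, so the word passes
through $m^{2s_j}$ tiles $D_{d+1}=W$, all of the same level. Each of these tiles
alone blocks the word. Indeed, once its interior is removed, what remains of its
set lies on two disjoint sides. To get the $r$-th cut, choose the $r$-th of these
tiles for every $u$.
\end{proof}

\begin{lemma}\label{pieces}
Choose a cut in each wire of level $k$, and remove from $\Sigma$ the interiors of
the tiles in these cuts. What remains is a finite disjoint union of compact sets,
each contained in the star of a tile of level $k$.
\end{lemma}

\begin{proof}
In each wire the remaining set splits into two compact halves, one missing the
output and the other missing the input. A gate that is not a wire is joined only
to wires. Unite its set with the halves at its terminals. Where two wires are
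joined, unite the two halves at the common terminal. These sets and the unused
halves form the required decomposition.
\end{proof}

\section{Proof of Proposition \ref{mainprop}}\label{sec:prop}

\begin{proof}[Proof of part (1)]
Call a tile $F$ \emph{regular} if its star consists of flat triangles. We first
note that for such a tile
\begin{equation}\label{flat}
\|\rho_{F,k}\|_p^p\le Cb^{(2-p)k}.
\end{equation}
To see this, take the function on $\St(F)$ that is affine on each triangle, equals
$1$ at the vertices of $F$, and vanishes at the other vertices. It is zero on
$\partial\St(F)$ and varies by at most $b^{-k}$ on a tile of level $|F|+k$. So we
may use the constant weight $b^{-k}$ on the $O(b^{2k})$ such tiles in $\St(F)$.

Fix a tile $T$; it is enough to treat one tile of each type. If $\M$ halts, put
$n=1$ and use empty cuts. Otherwise fix $j$, to be chosen below, and put
$n=m^{2s_j}$. For $1\le r\le n$, let $\K_r$ be the union of the $r$-th cuts from
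Lemma \ref{cuts} in the wires of level $|T|+k_0$ that meet $\St(T)$. By Lemma
\ref{pieces} and \eqref{k0}, every continuum in $\Sigma\cap\St(T)$ that joins $T$
to $\partial\St(T)$ meets the interior of a tile in $\K_r$.

We claim that for all sufficiently large $l$ the following holds. If $k\ge l$,
then each chain in $\Gamma_k(T)$ either meets a tile of every $\K_r$, or meets a
regular tile of level $|T|+l$. Otherwise there are a fixed $r$ and chains, with
$l\to\infty$, that meet neither a tile of $\K_r$ nor a regular tile of level
$|T|+l$. A subsequence converges in the Hausdorff sense to a continuum in
$\St(T)$ joining $T$ to $\partial\St(T)$. Each point of the chains lies in a tile
of level $|T|+l$ that touches a gate of that level, so the limit lies in $\Sigma$.
It avoids the interiors of the tiles in $\K_r$, which is a contradiction.

Fix such an $l\ge k_0$, so large that the tiles of the $\K_r$ have level at most
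$|T|+l$. For $k\ge l$ define a weight on the tiles of level $|T|+k$ by
\[
\rho=\frac1n\sum_{r=1}^n\sum_{K\in\K_r}\rho_{K,\,|T|+k-|K|}+\sum_F\rho_{F,\,k-l},
\]
where $F$ runs over the regular tiles of level $|T|+l$. By the claim, \eqref{k0}
and \eqref{cross}, every chain in $\Gamma_k(T)$ has $\rho$-length at least $1$.

The tiles $K$ are distinct and belong to at most $h+1$ levels. Their stars
therefore have overlap bounded independently of $j$. If $\M$ does not halt, there
are at most $Cnm^{j}$ of them, and $n^{1-p}m^j=t_j^{1-p}$. With \eqref{flat} we
obtain
\[
\|\rho\|_p^p\le C_1t_j^{1-p}\max_{k-l\le i<k}A_p(i)+C_2b^{(2-p)k},
\]
where $C_1$ does not depend on $j$, and $C_2$ does not depend on $k$. If $\M$
halts, the first term is absent. Otherwise we choose $j$ with
$C_1t_j^{1-p}\le\frac12$. Taking the maximum over the types gives
\[
A_p(k)\le\tfrac12\max_{k-l\le i<k}A_p(i)+C_2b^{(2-p)k}\qquad(k\ge l).
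\]
Hence $A_p(k)$ is bounded, and it tends to zero if $p>2$.
\end{proof}

\begin{proof}[Proof of part (2)]
Put $q=p/(p-1)$ and $\lambda=m^{-1/(p-1)}$. Then $1/m\le\lambda\le\frac14$ and
$t_j=m^{2s_j}\lambda^j$. Let $\nu$ be the uniform product measure on addresses.
For a tile $T$ of level $k$, let $\pi(T)$ be the measure of the set of $x$ with
$T\in\gamma_k(x)$, where $\gamma_k(x)$ is the chain from Lemma \ref{traj}. Our aim
is to prove that
\begin{equation}\label{energy}
\sum_{k\ge0}\ \sum_{|T|=k}\pi(T)^q\le6 .
\end{equation}

For each gate fix one terminal, the output in the case of $Y$, through which every
address passing the gate must go. If $T\in\gamma_k(x)$, then the address at this
terminal arises from $x$ by replacing a prefix $w$ by a word $w'$. The same
replacement applies to all addresses beginning with $w$. We call
$\lambda^{|w|-|w'|}$ the \emph{weight} of $T$ for $x$. It is multiplied by
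$\lambda$ when a letter is removed and by $\lambda^{-1}$ when one is inserted.

The actions are injective, so different $x$ have different addresses at $T$. The
set of $x$ with $T\in\gamma_k(x)$ is thus a disjoint union of cylinders $[w_i]$
whose images $[w_i']$ are also disjoint. Since $\sum_im^{-|w_i'|}\le1$, Jensen's
inequality gives
\[
\pi(T)^q=\Big(\sum_im^{-|w_i'|}\,m^{|w_i'|-|w_i|}\Big)^q
\le\sum_im^{-|w_i|}\lambda^{|w_i|-|w_i'|}.
\]
The right side is the $\nu$-integral of the weight of $T$. So \eqref{energy}
follows if, for each $x$, the weights of all tiles in all the chains $\gamma_k(x)$
add up to at most $6$.

Fix $x$. Define the \emph{cost} of a tile $T\in\gamma_k(x)$ as the total weight of
$T$ and its descendants in these chains, divided by the weight of $T$. In this sum
we count the tiles labelled $W$ but not their descendants. Below, $C$ denotes
constants that can be computed from the drawings and do not depend on $h$.

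Inside a merge, the chain meets one smaller merge and at most $C$ wires, each with
at most $\lambda$ times the weight of the parent. So merges have cost at most $C$,
and the same follows for the $P_i$. In $\Cs G$, an address beginning with
$\two^n\one$ meets $n+1$ nested copies of $\Cs G$, with relative weights
$1,\lambda,\dots,\lambda^n$, and then $G$. Each copy contributes at most $C$ wires
of comparable weight. The case of $\Fs G$ is simpler. By induction on their
construction, all our edits have cost at most $C$.

Suppose that $D$ receives an address beginning with $\ul a$, where the entries of
$a$ have sum $s$. After $r$ letters have been removed, the chain meets at most
$m^{2r}$ gates $D_i$, each of relative weight $\lambda^r$. As $m^2\lambda\ge2$, the
cost of $D$ is at most
\[
C\sum_{r=0}^{s+d}(m^2\lambda)^r\le Cm^{2s}\lambda^s .
\]

Now consider a tile $W_0$, and normalize its weight to be $1$. By \eqref{step}, the
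address reaches $S_{\sigma_j}$ after $j+1$ of its letters have been removed and
$s_j+d$ letters have been inserted. Step $j$ passes through one delay and through
$s_j+d+1$ rows of gates $M$. Each row contains at most $C$ gates and wires, and
all of these have weight at most $C\lambda^{j-s_j}$. Step $j$ therefore
contributes at most
\[
C\lambda^{j-s_j}\big(s_j+1+m^{2s_j}\lambda^{s_j}\big)\le Cm^{2s_j}\lambda^j=Ct_j ,
\]
where we used $(s+1)\lambda^{-s}\le(s+1)m^s\le m^{2s}$. Hence the cost of $W_0$ is
at most $C_0\sum_jt_j\le2^{h-1}$. This defines $C_0$.

In a tile $W$ of weight $1$, the chains meet $2^i$ tiles $W_{h-i}$ of weight
$\lambda^i$, for $0\le i\le h$. Since $2\lambda\le\frac12$, the tiles $W_0$ and
their descendants, down to the next tiles labelled $W$, have total weight at most
$\frac12$. The tiles above them have total weight at most $2$. Thus each
generation of tiles $W$ has at most half the weight of the previous one, and the
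sum of all weights is at most $3(1+\frac12+\frac14+\cdots)=6$. This proves
\eqref{energy}.

If all chains $\gamma_k(x)$ have $\rho$-length at least $1$, then integration and
H\"older's inequality give
\begin{equation}\label{holder}
1\le\sum_{|T|=k}\rho(T)\pi(T)\le\|\rho\|_p\Big(\sum_{|T|=k}\pi(T)^q\Big)^{1/q},
\end{equation}
and the last factor tends to zero by \eqref{energy}. The chains join opposite
sides of the base square. For a fixed large $k_1$, none of them lies in the star
of a tile of level $k_1$. By \eqref{cross} we may take
$\rho=\sum_{|K|=k_1}\rho_{K,k-k_1}$, for which $\|\rho\|_p^p$ is at most a constant
times $A_p(k-k_1)$. Therefore $A_p(k)\to\infty$.

Finally, take a ring separating those two sides. Each $\gamma_k(x)$ contains a
curve that crosses the ring and meets no other tiles of level $k$. Arguing as in
\eqref{holder}, and using $q\le2$, we get
\[
H_\rho^2/\|\rho\|_2^2\le\sum_{|T|=k}\pi(T)^2\le\sum_{|T|=k}\pi(T)^q\to0 .
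\]
So the rule is not conformal.
\end{proof}

\section{Proof of Theorem \ref{jacthm}}
Slow $\M$ down so that $s_j\le j$, and take $m=2$ and $h=2d$. We keep the circuits
of Section \ref{sec:circ} but draw them in a square grid.

Each gate is a square divided into $b^2$ equal squares, where $b$ is now a large
integer. The two ports of a terminal are edges placed symmetrically near its
points of trisection. They are numbered from right to left as seen in the
direction of travel. The merge has its terminals on three different sides, and
each wire has a straight version and turning versions. Inside a model, gates are
single squares of the grid. Connections are disjoint paths of squares labelled
$W$, and for $i\ge1$ the rows of $W_i$ are paths of squares labelled $W_{i-1}$.
These squares meet the boundary of the model only in ports, and all other squares
are discarded.

There are finitely many circuits and they are planar. So such drawings exist for
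large $b$, and they can be found by a search. Starting from the unit square
labelled $W$, we obtain a graph-directed self-similar set $\Sigma$. At most
$(b^2-1)^k$ squares remain at level $k$. Lemma \ref{traj} and the results of
Section \ref{sec:sep} used neither the shapes nor the lengths of the connections,
so they remain valid.

Suppose that $\M$ does not halt, and let $\mu=\omega\,dx$. Fix an address $x$. The
chains $\gamma_k(x)$ join the two distinct points with this address on the input
and the output. Every square in them meets $\Sigma$, so a ball of radius
$10b^{-k}$ centered in such a square has measure at most $Cb^{-4k}$. Choosing one
point in each square, we get sequences for which the sum in \eqref{wmdm} is at
most $C(b^2-1)^kb^{-2k}$. This tends to zero. Hence \eqref{wmdm} fails, and (2)
follows.

Suppose now that $\M$ halts. Apply Lemma \ref{pieces} with empty cuts, using the
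same splitting in all wires with the same label. There are finitely many
configurations of neighbouring squares. So for some $c>0$ and every $k$, the set
$\Sigma$ is a union of pieces of diameter at most $5b^{-k}$ whose mutual distances
are at least $cb^{-k}$. That is, $\Sigma$ is uniformly disconnected. Weights given
by powers of the distance to such sets were studied by Semmes \cite{Sem}, and in
the plane the required map is easily constructed.

Take the closed squares of the grid of side $b^{-k}$ that meet $\Sigma$, and
enlarge each by $b^{-k}/3$ on all sides. Their union is a polygonal surface with
boundary, whose components have diameter at most $Cb^{-k}$. Filling in its holes
gives a disjoint union $E_k$ of closed discs with the same bound. We have
$E_{k+1}\subset\operatorname{int}E_k$ and $\bigcap_kE_k=\Sigma$, and
\[
\dist(\cdot,\Sigma)\approx b^{-k}\quad\text{on }E_k\setminus E_{k+1}.
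\]
Let $\phi_k$ be a piecewise linear homeomorphism of the plane that is the identity
outside $E_k$ and is a homothety of ratio $1/b$ on each disc of $E_{k+1}$. Up to
similarity, there are finitely many configurations of a disc of $E_k$ and the
discs of $E_{k+1}$ in it. We may therefore choose the $\phi_k$ uniformly
bi-Lipschitz.

The map $f_k=\phi_0\circ\dots\circ\phi_k$ is a homothety of ratio $b^{-k-1}$ on each
disc of $E_{k+1}$. It follows that the $f_k$ are uniformly quasiconformal. They
converge to a quasiconformal map $f$, which is the identity outside $E_0$ and
agrees with $f_k$ on $E_k\setminus E_{k+1}$. There
$J_f\approx b^{-2k}\approx\omega$. Since $\Sigma$ has measure zero, this proves
(1). \qed

\section{Concluding remarks}
Theorem \ref{mainthm} can be applied to a machine that searches for a
contradiction in ZFC. If ZFC is consistent, the resulting sphere is not a
quasisphere, and this cannot be proved in ZFC.

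More generally, the theorem shows that the rules which fail to give quasispheres
cannot be listed by an algorithm. So there is no complete family of finitely
checkable obstructions, of the kind that Thurston's multicurves provide for
branched coverings. Our argument does not exclude finite certificates in the
opposite direction.

\begin{question}
Can the subdivision rules that give quasispheres be listed by an algorithm?
\end{question}

In Theorem \ref{jacthm}, the weights that are not Jacobians already fail to define
metric doubling measures. It is natural to ask what happens once this necessary
condition is granted.

\begin{question}
Is comparability to a quasiconformal Jacobian undecidable among self-similar
metric doubling measures on the plane?
\end{question}

Finally, the spheres constructed here are flat on a dense open set, and their
conformal dimension is carried by a nowhere dense subset. Boundaries of groups are
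far more homogeneous, and our construction does not apply to them.

\begin{question}
Is the conformal dimension of the boundary of a hyperbolic group always a
computable number?
\end{question}

\end{document}
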